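\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Osc}{Osc}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Exponential mixing of Anosov flows]{Smooth non-integrable Anosov flows are exponentially mixing in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A transitive $C^\infty$ Anosov flow, in any dimension, is exponentially mixing for all equilibrium measures with H\"older potential if and only if its stable and unstable bundles are not jointly integrable. In dimension three, the Bowen--Ruelle conjecture holds for $C^r$ flows when $r>2$ and fails when $r=2$.
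\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold. By a $C^r$ flow we mean the flow $g=\{g^t\}$ of a nowhere vanishing $C^r$ vector field $X$. It is called \emph{Anosov} if $TM=E^s\oplus\R X\oplus E^u$ for continuous invariant bundles such that $Dg^t|_{E^s}$ and $Dg^{-t}|_{E^u}$ decay exponentially as $t\to+\infty$. The two bundles are \emph{jointly integrable} if $E^s\oplus E^u$ is tangent to a $C^1$ foliation.

The Bowen--Ruelle conjecture, which grew out of a question in \cite{BR}, predicts that a topologically mixing Anosov flow mixes exponentially for every equilibrium measure with H\"older potential. Its analogue for Axiom A flows fails because of locally constant roof functions \cite{Rue}. Dolgopyat \cite{Dol} found the basic cancellation mechanism and applied it to flows with $C^1$ strong foliations. Liverani \cite{L} treated contact flows with their volume, and Stoyanov \cite{Sto} contact flows with general equilibrium measures; see \cite{KMNW} for time changes of hyperbolic geodesic flows. Butterley and War \cite{BW} treated the SRB measure when $E^s$ is $C^{1+}$. Building on \cite{Tsu}, Tsujii and Zhang \cite{TZ} proved the conjecture for $C^\infty$ flows in dimension three. The number of derivatives they need depends on the ratios of the hyperbolicity rates.

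In \cite{BW} the conjecture is split into two statements about transitive Anosov flows:
\begin{enumerate}
\item[(A)] if the flow is mixing, then $E^s$ and $E^u$ are not jointly integrable;
\item[(B)] if they are not jointly integrable, then the flow mixes exponentially.
\end{enumerate}
Statement (A) is a topological problem going back to Plante, who proved it when $E^s$ or $E^u$ is one-dimensional \cite[Theorem 3.7]{P}. In this paper we prove (B) and its converse for $C^\infty$ flows in every dimension. We also find the exact regularity threshold for the theorem of Tsujii and Zhang.

\subsection{Main results}

Let $g$ be a transitive Anosov flow and $\nu_F$ the equilibrium measure of a H\"older function $F$. We call $g$ \emph{exponentially mixing} for $\nu_F$ if there are $C,\kappa>0$ such that
\begin{equation}\label{eq:mix}
\Big|\int \Phi\circ g^t\,\Psi\,d\nu_F-\int\Phi\,d\nu_F\int\Psi\,d\nu_F\Big|\le Ce^{-\kappa t}\|\Phi\|_{C^1}\|\Psi\|_{C^1}
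\end{equation}
for all $t>0$ and $\Phi,\Psi\in C^1(M)$. By mollification and the uniform boundedness principle, this is equivalent to the definition with H\"older test functions in \cite{TZ}.

\begin{thm}\label{thm:main}
For a transitive $C^\infty$ Anosov flow $g$ on a closed manifold of any dimension, the following are equivalent:
\begin{enumerate}
\item $E^s$ and $E^u$ are not jointly integrable;
\item $g$ is exponentially mixing for $\nu_F$ for every H\"older potential $F$;
\item $g$ is exponentially mixing for $\nu_F$ for some H\"older potential $F$.
\end{enumerate}
\end{thm}

No bunching, regularity of the foliations or doubling property of the measure is assumed. For $C^\infty$ flows the Bowen--Ruelle conjecture is therefore equivalent to (A).

\begin{cor}\label{cor:BR}
The Bowen--Ruelle conjecture holds for $C^\infty$ Anosov flows of codimension one, for those with no global cross-section, and for those on manifolds with first Betti number at most one.
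\end{cor}

\begin{thm}\label{thm:3d}
Let $r>2$ be a real number. A topologically mixing $C^r$ Anosov flow on a closed $3$-manifold is exponentially mixing for $\nu_F$ for every H\"older potential $F$.
\end{thm}

\begin{thm}\label{thm:C2}
Let $X_0$ generate the unit time suspension of the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\T^2$. For a residual set of positive $\varrho\in C^2(M)$, the volume-preserving $C^2$ Anosov flow of $X_0/\varrho$ is topologically mixing, but not exponentially mixing for its volume.
\end{thm}

The volume is an equilibrium measure with H\"older potential, so the conjecture is false in the class $C^2$. In particular Theorem \ref{thm:C2} contradicts the statement announced in the preprint \cite[Theorem C]{Ar}.

Let $\pi(T)$ be the number of prime periodic orbits of period at most $T$, and $h$ the topological entropy.

\begin{thm}\label{thm:orbits}
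If $g$ satisfies the conditions of Theorem \ref{thm:main}, or the hypotheses of Theorem \ref{thm:3d}, then $\pi(T)=\operatorname{li}(e^{hT})+O(e^{cT})$ for some $c<h$.
\end{thm}

We do not settle (A), nor (B) for $2<r<\infty$ in dimension greater than three.

\subsection{Plan of the proof}

To a word $w$ of a Markov coding we attach the largest temporal distance $D(w)$ inside its cylinder. At frequency $b$, cancellation takes place on words with $D(w)\approx1/b$. Section \ref{sec:markov} formulates a condition on the way $D$ changes when a word is extended, and reduces the positive results to three propositions. Scales that depend on the point were used in \cite{TZ}, and cylinders in place of balls in Stoyanov's work \cite{Sto}.

Section \ref{sec:lower} bounds $D$ from below. We use a quantitative form of Journ\'e's lemma \cite{Jou}, obtained by the Fourier method of \cite{HK}; compare also \cite{We}.

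Section \ref{sec:templates} contains the main argument. The templates of \cite{Tsu,TZ} record $E^s$ along an unstable leaf; see \cite{EPZ} for a development of this idea. We record high jets of the stable leaves instead. This places all temporal functions, up to a negligible error, in one finite-dimensional space. A determinant count, in the spirit of \cite{CM,Kl}, shows that this space stays in a compact family at most scales. Dividing out a maximal set of smooth relations among the templates prevents the limits from degenerating. Section \ref{sec:3d} replaces these two sections by direct estimates in dimension three.

Section \ref{sec:dolg} runs the majorant scheme of \cite{Dol}. Section \ref{sec:C2} proves Theorem \ref{thm:C2}: a $C^2$-small perturbation reproduces Ruelle's example on an invariant set of almost full entropy.

\section{Basic properties of Anosov flows}\label{sec:basic}

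The letters $C$ and $c$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such factors. We write $\|\cdot\|_k$ for $C^k$ norms, $\cJ^l_z$ for the $l$-jet at $z$, and $\Osc_Y\phi=\sup_{x,x'\in Y}|\phi(x)-\phi(x')|$.

The strong foliations are denoted by $W^s,W^u$ and the weak ones by $W^{cs},W^{cu}$. Their leaves are uniformly $C^r$ and their holonomies are H\"older. If $r=\infty$, the local leaves depend H\"older continuously on the point in every $C^k$ topology. In that case the conditional densities of the Riemannian volume on local strong leaves are also bounded in every $C^k$ norm \cite[Section 3]{We}.

Let $\omega$ be the continuous invariant $1$-form with $\omega(X)=1$ and kernel $E^s\oplus E^u$. For $z$ near $y$, let $t^u_y(z)$ be the small $t$ for which $W^u_{loc}(z)$ meets $g^tW^s_{loc}(y)$, and define $t^s_y$ symmetrically. These functions are uniformly H\"older, constant along $W^u$ and $W^s$ respectively, and have derivative $1$ along $X$.

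The difference $t^u_y(z)-t^s_y(z)$ is the \emph{temporal distance}. Up to sign, it is the flow time needed to close the quadrilateral of strong leaves with opposite corners on the local orbits of $y$ and $z$. It is invariant under the flow and additive under subdivision. It vanishes identically exactly when $E^s$ and $E^u$ are jointly integrable \cite{P}, and then $t^u_y$ is $C^1$ with differential $\omega$.

\begin{lemma}\label{lem:JI}
If $E^s$ and $E^u$ are jointly integrable, then \eqref{eq:mix} fails for every $F$, and $g$ has a global cross-section. If also $b_1(M)\le1$, then $g$ is not topologically mixing.
\end{lemma}

\begin{proof}
The form $\omega$ has a class in $H^1(M,\R)$, which is nonzero on closed orbits. Let $d=b_1(M)$ and let $Q$ be large. By Dirichlet's theorem there are an integer $1\le b\le Q$ and a smooth closed form $\beta$ with $\|\beta\|_0\le CQ^{-1/d}$ such that $b\omega+\beta$ has integer periods. So there is a $C^1$ map $u:M\to S^1$ with $du=2\pi i(b\omega+\beta)u$. Its fibres are global cross-sections, and
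\[
\|u\|_1\le CQ,\qquad |u\circ g^t-e^{2\pi ibt}u|\le CtQ^{-1/d}.
\]
Taking $t=1/(2b)$ shows that $\int u\,d\nu_F\to0$ as $Q\to\infty$. At $t=(\log Q)^2$ the correlation of $u$ and $\bar u$ therefore tends to $1$ in modulus, contrary to \eqref{eq:mix}. If $d=1$, a real multiple of $\omega$ has integer periods, which gives a nonconstant continuous eigenfunction.
\end{proof}

\section{Markov partition and complex transfer operator}\label{sec:markov}

\subsection{Return time and temporal function}

Fix a Markov partition $\Pi=\bigsqcup_\alpha\Pi_\alpha$ of small size \cite{Bow,Rat2}, in the form used in \cite{Dol,TZ}. Thus $\Pi_\alpha$ consists of the points $W^s_{loc}(z)\cap W^{cu}_{loc}(y)$ with $z\in U_\alpha$ and $y\in S_\alpha$. Here $U_\alpha$ and $S_\alpha$ lie in a strong unstable and a strong stable leaf, and each is the closure of its interior. We may assume that the associated one-sided subshift $(\Sigma,\sigma)$ is mixing. The return time is a H\"older function $\tau$ on $\Sigma$, with Birkhoff sums $\tau_m$.

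All words and concatenations are admissible. We write $|w|$ for the length of $w=w_0w_1\cdots$, $[w]\subset\Sigma$ for its cylinder, and $x_{[i,j]}=x_i\cdots x_j$. The constant $\theta\in(0,1)$ is close to $1$ and will be increased finitely many times.

A \emph{past} is a sequence $p=(\dots,p_{-1},p_0)$. It codes a point of $S_{p_0}$, whose local strong unstable leaf we call $W_p$. For $x\in[p_0]$, write the point of $\Pi$ with past $p$ and future $x$ as
\[
g^{h_p(x)}(z_p(x)),\qquad z_p(x)\in W_p .
\]
The \emph{temporal functions} $h_p$ and the maps $z_p$ are uniformly H\"older and continuous in $p$. The set $U_p=z_p([p_0])$ is a holonomy image of $U_{p_0}$. For each symbol $\alpha$ there is a past with $U_p=U_\alpha$, and for this past $h_p=0$.

If $v$ has length $m$, a time map of the flow sends $W_{pv}$ into the leaf of $W_p$. This contraction $\gamma_{p,v}$ satisfies $\gamma_{p,v}\circ z_{pv}\circ\sigma^m=z_p$ on $[p_0v]$. Comparing flow times gives
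\begin{equation}\label{eq:cocycle}
h_{pv}\circ\sigma^m=h_p+\tau_m+\text{const}\quad\text{on }[p_0v].
\end{equation}
Define
\[
D(w)=\sup\{\Osc_{[w]}(h_p-h_{p'}) : p_0=p'_0=w_0\}.
\]
This is the largest temporal distance of a quadrilateral whose corners follow the itinerary $w$. Hence the reversed flow, coded by the same rectangles slid along orbits, has the same function $D$ with words read backwards.

\begin{lemma}\label{lem:D}
We have $D(vw),D(wv)\le D(w)\le C\theta^{|w|}$ and $\Osc_{[w]}\tau_{|v|}(v\,\cdot)\le D(w)$. If $p$ ends in $vw_0$, then $\Osc_{[w]}(h_p-\tau_{|v|}(v\,\cdot))\le D(vw)$.
\end{lemma}

\begin{proof}
Since one temporal function vanishes for each symbol, $\Osc_{[w]}h_p\le D(w)$. The statements follow from this, \eqref{eq:cocycle} and the H\"older bound.
\end{proof}

\subsection{Equilibrium measure}

The measure $\nu_F$ corresponds to the Gibbs measure $\nu$ on $\Sigma$ of a H\"older function $f$ (see \cite{PP}). Set
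\[
\cL_{a,b}u(x)=\sum_{\sigma y=x}e^{f(y)+(a+ib)\tau(y)}u(y),\qquad \cM=\cL_{0,0},
\]
and normalize $f$ so that $\cM1=1$. Let $|u|_\theta=\sup_w\theta^{-|w|}\Osc_{[w]}u$ and $\|u\|_{\theta,b}=\max(\sup|u|,|u|_\theta/|b|)$.

A property of $x\in\Sigma$ depending on an integer $n$ is \emph{likely} if, for some $c>0$ and all large $n$, it fails on a set of measure at most $e^{-cn}$.

\begin{lemma}\label{lem:trials}
Given $N\ge1$ and $0<\lambda<1$, there is $c>0$ with the following property. Take any finite set of words, called trials, and give each trial $w$ a continuation $v(w)$ of length at most $N$. Let $T(x)$ count the trials with $x\in[w]$, and let $S(x)$ count the successes, that is, the trials with $x\in[wv(w)]$. Then $\int\lambda^Se^{cT}d\nu\le1$.
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to show $\int\lambda^{NS}e^{cNT}d\nu\le1$ when the lengths of the trials are congruent modulo $N$. Each trial is then decided before the next one begins. By the Gibbs property it succeeds with conditional probability at least some $\beta=\beta(N)>0$. Choose $c$ with $e^{cN}(1-\beta+\beta\lambda^N)\le1$ and condition successively.
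\end{proof}

\subsection{A criterion for exponential decay}

\begin{defi}\label{def:bal}
The flow is \emph{balanced} for $\nu$ if there is $L_0>0$ with the following property. For every $L\ge4$ there are $\Lambda>0$ and $\vartheta\in(0,1)$, and then for every $\epsilon>0$ there is $C$, such that the following is likely. There are sets of integers $I,J\subset[0,Ln]$, each omitting at most $\epsilon n$ integers of this interval, such that for $i\in I$, $j,j'\in J$ with $i+n\le j\le j'$, the word $w=x_{[i,j]}$ satisfies
\begin{align}
D(w)&\ge e^{-L_0|w|},\tag{B1}\\
D(vw),\ D(wv)&\le C(\vartheta^{|v|}+\vartheta^n)D(w)\quad\text{for all }v,\tag{B2}\\
D(w)&\le Ce^{\Lambda(j'-j)}D(x_{[i,j']}).\tag{B3}
\end{align}
\end{defi}

It is essential that $\Lambda$ and $\vartheta$ do not depend on $\epsilon$.

\begin{prop}\label{prop:smooth}
A transitive $C^\infty$ Anosov flow whose bundles are not jointly integrable is balanced.
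\end{prop}

\begin{prop}\label{prop:3d}
Let $\dim M=3$ and $r>2$. A transitive $C^r$ Anosov flow whose bundles are not jointly integrable is balanced for a suitable Markov partition, after reversing time if necessary.
\end{prop}

\begin{prop}[Dolgopyat's estimate]\label{prop:dolg}
If the flow is balanced and $\theta$ is close enough to $1$, there are $C,c>0$ such that $\|\cL_{a,b}^{\lceil C\log|b|\rceil}\|_{\theta,b}\le|b|^{-c}$ whenever $|a|<c$ and $|b|>C$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:3d}, \ref{thm:orbits} and Corollary \ref{cor:BR}]
In dimension three, topological mixing excludes joint integrability \cite{P}. The conclusions are unchanged by time reversal. So under Theorem \ref{thm:main}(1), or the hypotheses of Theorem \ref{thm:3d}, we may use Proposition \ref{prop:dolg}.

For $b\ne0$ the spectral radius of $\cL_{0,b}$ is less than $1$. Otherwise $e^{ib\tau}$ would be cohomologous to a constant \cite[Chapter 4]{PP}, and so would all its powers, contrary to the estimate. These spectral bounds imply exponential mixing by \cite{Dol}, and for $F=0$ they imply the orbit count by \cite{PS}. Both deductions use only the symbolic model; they are applied with H\"older norms in \cite[Section 3]{TZ}.

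Lemma \ref{lem:JI} gives (3)$\Rightarrow$(1). Together with \cite[Theorem 3.7]{P} it also gives the corollary.
\end{proof}

\section{Temporal function and non-integrability}\label{sec:lower}

In this section and the next, $g$ is as in Proposition \ref{prop:smooth}. Put $\Delta(y,\ell)=\sup_{B(y,\ell)}|t^u_y-t^s_y|$.

\begin{lemma}\label{lem:journe}
Suppose that for every $L$ there are arbitrarily small $\ell$ and points $y$ with $\Delta(y,\ell)<\ell^L$. Then $\omega$ is $C^1$.
\end{lemma}

\begin{proof}
Choose a metric with $\|Dg^{-t}|_{E^u}\|\le e^{-\chi_0t}$ and $\|Dg^{-t}\|\le e^{\chi_*t}$ for $t>0$. Fix $k\ge4$ with $(k-1)\chi_0>\chi_*$. For a section $\beta$ of $T^*M$, let $\|\beta\|_{l,y}$ be its $C^l$ norm on the unit disc of $W^u(y)$. By the chain rule,
\[
\|g^t_*\beta\|_{l,g^ty}\le C_le^{(\chi_*-l\chi_0)t}\|\beta\|_{l,y}+C_{l,t}\|\beta\|_{l-1,y}.
\]
By interpolation there is thus $t_0$ such that
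\begin{equation}\label{eq:LYform}
\|g^{t_0}_*\beta\|_{l,g^{t_0}y}\le\tfrac12\|\beta\|_{l,y}+C\|\beta\|_{0,y},\qquad l=k-1,\ k.
\end{equation}

Let $\Delta(y,\ell)<\ell^L$. In a chart, let $\Phi$ be the product of $t^u_y$ with a standard cutoff supported in $B(y,\ell)$ and equal to $1$ on $B(y,\ell/2)$. Every frequency $\xi$ has size at least $c|\xi|$ on one of $E^u$, $\R X$, $E^s$ throughout this ball. Disintegrate the volume along the corresponding foliation and integrate by parts on the leaves. In the last case first replace $t^u_y$ by $t^s_y$. This gives
\[
|\widehat\Phi(\xi)|\le C_N(1+\ell|\xi|)^{-N}+C\ell^L\quad\text{for all }N.
\]
Let $A=k+1+\dim M$ and $R=\ell^{-L/A}$. Let $\Phi_R$ be a mollification of $\Phi$ at scale $1/R$ with frequencies in $|\xi|\le R$. Then $\|\Phi_R\|_{k+1}\le C\ell^{-A}$, and $|\Phi_R-\Phi|\le C\ell^{-1}R^{-c}$ by H\"older continuity. On $B(y,\ell/2)$ the function $\Phi_R$ is therefore close to both $t^u_y$ and $t^s_y$. Interpolating between $C^0$ and $C^2$ along each of the three foliations, we get
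\[
|d\Phi_R-\omega|\le\ell^{L'}\quad\text{on }B(y,\ell/4),
\]
where $L'\to\infty$ as $L\to\infty$.

Push $d\Phi_R$ forward by the flow. After time $C\log(1/\ell)$ the image of this ball contains the unit unstable disc about the image of $y$, and the $C^k$ norm there is at most $\ell^{-C}$. By \eqref{eq:LYform} the norm is bounded after a further time $C\log(1/\ell)$, provided the $C^0$ norm stays bounded. These constants do not depend on $L$. Since $\omega$ is invariant, for large $L$ the form stays within $\ell$ of $\omega$ during all this time.

Letting $\ell\to0$ and passing to a limit of discs, we find an unstable disc on which $\omega$ is $C^{k-1}$. Its forward orbit is dense by transitivity. By \eqref{eq:LYform}, $\|\omega\|_{k-1,z}$ is then bounded for a dense set of $z$. Hence $\omega$ is uniformly $C^{k-2}$ along all unstable leaves. The same argument applies to stable leaves, and $\omega$ is smooth along orbits. A function that is uniformly $C^2$ along these three foliations is $C^1$ \cite{Jou}.
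\end{proof}

\begin{prop}\label{prop:lower}
There are a word $w_*$ and $L_0>0$ such that $D(w)\ge e^{-L_0|w|}$ for every long word $w$ containing $w_*$.
\end{prop}

\begin{proof}
We first find $L$ and an open set $O$ meeting $\Pi$ such that $\Delta(y,\ell)\ge\ell^L$ for all $y\in O$ and all small $\ell$. If $\omega$ is not $C^1$, Lemma \ref{lem:journe} allows $O=M$.

If $\omega$ is $C^1$, then $d\omega\not\equiv0$ by non-integrability. By invariance, $d\omega$ pairs only $E^u$ with $E^s$. So $d\omega(\xi,\eta)\neq0$ for some $\xi\in E^u$, $\eta\in E^s$ at some point of $\Pi$. Extend $\xi,\eta$ continuously. By Stokes' formula, a nearby quadrilateral with sides $\ell\xi+o(\ell)$ and $\ell\eta+o(\ell)$ has temporal distance $\pm\ell^2d\omega(\xi,\eta)+o(\ell^2)$, uniformly. So $L=3$ works on a neighbourhood $O$.

Choose $w_*$ so that its cylinder, centred at the middle letter, lies in $O$. If $w$ contains $w_*$, the corresponding cylinder of $w$ is a subrectangle of $\Pi\cap O$. Its two sides contain balls of radius $e^{-C|w|}$, since they are images of whole sides under the flow and holonomy. As holonomies are H\"older, the local orbits through this subrectangle cover a ball $B(y,e^{-C|w|})$ with $y\in O$. Thus $D(w)\ge\Delta(y,e^{-C|w|})$.
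\end{proof}

\section{Templates and the proof of Proposition \ref{prop:smooth}}\label{sec:templates}

\subsection{Construction of charts}

Around each $\Pi_\alpha$ take a flow box with coordinates $(z,y,t)$, in which $X=\partial_t$, unstable leaves are graphs over the $z$-space and stable leaves are graphs over the $y$-space, with small slopes. Subtracting the graph of $W_p$ gives the \emph{chart of $p$}, in which $W_p=\{y=t=0\}$. These charts depend continuously on $p$ in every $C^k$ topology.

We identify points of $W_p$ with their $z$-coordinates, and fix a closed ball $B$ such that $U_p\subset\frac12B$ for all $p$. The charts are defined over a much larger ball. For $\gamma=\gamma_{p,v}$ and $|v|=m$, the chain rule gives
\begin{equation}\label{eq:gamma}
\|D\gamma\|_k\le C_k\theta^m,\qquad \|D^k\gamma^{-1}\|_0\le C_ke^{k\chi m},
\end{equation}
with $\chi$ depending only on the flow and the partition. For large $m$ we have $\gamma(B)\subset B$.

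\subsection{Approximation of temporal functions}

In the chart of $p$, the stable leaf of $(z,0,0)$ is a graph $y\mapsto(Z(y),y,T(y))$. Let $a_\beta(z)$, $|\beta|\ge1$, be the Taylor coefficients of $(Z,T)$ at $y=0$. Give the components of $a_\beta$ the weight $|\beta|$. The \emph{template} of order $K$ is the vector $e_p(z)\in\R^q$ of all monomials in these components of weight at most $K$, including the monomial $1$. It is uniformly H\"older in $z$ and continuous in $p$.

\begin{lemma}\label{lem:A}
We have $e_p\circ\gamma_{p,v}=A_{p,v}\,e_{pv}$ for a cocycle of invertible matrix functions with $\|A_{p,v}^{\pm1}\|_k\le C_ke^{\Lambda_*|v|}$ for all $k$. Here $\Lambda_*$ depends on $K$ but not on $k$.
\end{lemma}

\begin{proof}
Let $|v|=1$ and treat the $a_\beta$ as variables. Call a power series in $y$ \emph{graded} if its coefficient of $y^\beta$ is a polynomial of weight at most $|\beta|$, with coefficients smooth in $z$. Graded series are preserved by products, by composition with smooth functions, and by substitutions $y=G'(y')y'$ with $G'$ a graded matrix.

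The transition between the two charts preserves $\{y=0\}$. Along the graph, the new $y$-coordinate is therefore $y'=G(y)y$ with $G$ graded and $G(0)$ invertible. Iterating $y=G(y)^{-1}y'$ gives $y=G'(y')y'$ with $G'$ graded. So the image graph is given by graded series in $y'$. Thus the transition acts linearly on polynomials of weight at most $K$, with a matrix that is uniformly smooth in $z$. The inverse transition gives the inverse matrix.

For $|v|=m$, the matrix is a product of $m$ such matrices composed with contractions. A $k$-th derivative of the product has at most $m^k$ terms, each with at most $k$ differentiated factors. This gives the bound.
\end{proof}

\begin{lemma}\label{lem:approx}
For every $Q$ there is $K$ with the following property. If $p,p'$ share their last $n$ symbols, there is $\eta:B\to(\R^q)^*$ with $\|\eta\|_k\le C_k$ for all $k$ and
\[
|h_{p'}-h_p-(\eta\cdot e_p)\circ z_p|\le Ce^{-Qn}.
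\]
\end{lemma}

\begin{proof}
In the chart of $p$ write $W_{p'}=\{y=\varphi(z),\,t=\psi(z)\}$. The functions $\varphi,\psi$ are bounded in every $C^k$, and $\|\varphi\|_1\le C\theta^n$. The points with future $x$ and pasts $p,p'$ lie on one strong stable leaf. Using the graph $(Z,T)$ through $z=z_p(x)$, we get
\begin{equation}\label{eq:exact}
h_{p'}(x)-h_p(x)=T(y)-\psi(Z(y)),\quad\text{where } y=\varphi(Z(y)).
\end{equation}
Both the solution $y$ and the Lipschitz constant of $\varphi\circ Z$ are $O(\theta^n)$. Replace $Z,T$ by their Taylor polynomials of degree $l$ at $0$, and $\varphi,\psi$ by theirs at $z$. Then replace $y$ by the $l$-th step of the fixed point iteration started at $0$. The total error is $O(\theta^{ln})$.

The result is a polynomial in the $a_\beta(z)$ whose weight is bounded in terms of $l$. Its coefficients are polynomials in derivatives of $\varphi$ and $\psi$ at $z$. It remains to take $l$ large.
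\end{proof}

For $\xi:B\to(\R^q)^*$ put $T_v\xi=(\xi\circ\gamma_{p,v})A_{p,v}$, and extend $T_v$ to maps with values in the exterior algebra of $(\R^q)^*$. It respects wedge products and commutes with $\iota_e$, the contraction with the template. After increasing $\Lambda_*$, for large $m=|v|$ and $z\in B$ we have
\begin{align}
\|T_v\xi\|_k&\le C_ke^{\Lambda_*m}\big(\theta^{km}\|\xi\|_k+|\cJ^{k-1}_{\gamma(z)}\xi|\big),\label{eq:LY}\\
|\cJ^l_zT_v\xi|&\ge e^{-\Lambda_lm}|\cJ^l_{\gamma(z)}\xi|,\qquad |T_v\xi(z)|\le Ce^{\Lambda_*m}|\xi(\gamma(z))|.\label{eq:jets}
\end{align}
For \eqref{eq:LY}, split $\xi$ into its Taylor polynomial of degree $k-1$ at $\gamma(z)$ and a remainder. By \eqref{eq:gamma}, the remainder composed with $\gamma$ has $C^k$ norm $O(\theta^{km}\|\xi\|_k)$. The first bound in \eqref{eq:jets} holds because each single step acts on $l$-jets by a uniformly invertible linear map.

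\subsection{A finite-dimensional space}

A \emph{relation} is a $(\R^q)^*$-valued map $\eta$ with $\eta\cdot e_p=0$. Consider the largest number of pointwise independent $C^k$ relations on a nonempty open subset of some $U_p$. This number does not increase with $k$, so it has a constant value $d<q$ for $k\ge k_0$. We need two consequences.

\begin{enumerate}
\item[(R1)] For each $k$ and each symbol $\alpha$, some past ending in $\alpha$ has $d$ independent $C^k$ relations on all of $B$. Indeed, every nonempty open subset of $U_p$ contains $\gamma_{p,v}(B)$ for some $v$ ending in $\alpha$, and $T_v$ preserves relations.
\item[(R2)] A $C^{k_0}$ map $\xi$ of exterior degree $d+1$ with $\iota_e\xi=0$ on an open subset of $U_p$ vanishes there. Indeed, near a point where $\xi\ne0$, its contractions with constant $d$-vectors include $d+1$ independent relations.
\end{enumerate}

Below, functions on $B$ are also viewed as functions on $[p_0]$ through $z_p$.

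\begin{prop}\label{prop:V}
Fix integers $K,K'$. There are $\Lambda>0$ and $\vartheta\in(0,1)$ such that, for every $\epsilon>0$ and every symbol $\alpha$, there are a past $p$ ending in $\alpha$, a space $\cV$ of functions on $B$, and $C>0$ with these properties.
\begin{enumerate}
\item If $\eta$ is $C^{K'+1}$ on a ball of radius $\ell$ in $B$, then on this ball $\eta\cdot e_p$ is within $C\ell^{K'+1}\|\eta\|_{K'+1}$ of an element of $\cV$.
\item For $x\in[\alpha]$ it is likely that some $J\subset[0,n]$, omitting at most $\epsilon n$ integers, satisfies
\begin{align*}
\Osc_{[x_{[0,j]}v]}h&\le C\vartheta^{|v|}\Osc_{[x_{[0,j]}]}h,\\
\Osc_{[x_{[0,j]}]}h&\le Ce^{\Lambda(j'-j)}\Osc_{[x_{[0,j']}]}h
\end{align*}
for all $h\in\cV$, all $j\le j'$ in $J$ and all $v$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N=1+(q-d)\binom{K'+\dim E^u}{K'}$. The integer $k>k_0+K'+N+2$ will be chosen in terms of $\epsilon$. Take $p$ from (R1), and let $\Omega$ be the wedge product of its $d$ relations. Complete them to a $C^k$ frame over $B$ by $\zeta_1,\dots,\zeta_{q-d}$, where $\zeta_1$ is the constant covector with $\zeta_1\cdot e_p=1$. Let $V$ consist of the sums $\sum P_i\zeta_i$ with $P_i$ polynomials of degree at most $K'$. Set
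\[
\cV=\{\eta\cdot e_p:\eta\in V\},\qquad E=\R\Omega\oplus(V\wedge\Omega).
\]
Taylor's formula gives (1). The space $\cV$ contains the constants, and
\begin{equation}\label{eq:wedge}
\iota_e(\eta\wedge\Omega)=(\eta\cdot e_p)\,\Omega .
\end{equation}
Since $\Omega$ and the $\zeta_i\wedge\Omega$ are pointwise independent, $\cJ^{K'}_z$ is injective on $E$ for every $z\in B$. Moreover $\dim E=N$, which does not depend on $k$.

Given $x$, write $p^j=px_1\cdots x_j$. Let $E_j$ and $\Omega_j$ be the images of $E$ and $\Omega$ under $T_{x_1\cdots x_j}$.

\smallskip
\emph{Step 1: compactness at most times.} Let $m$ be large in terms of $k$. For a multiple $j$ of $m$, call $x_{[0,j]}$ a \emph{trial} if there is $z\in U_{p^j}$ with
\begin{equation}\label{eq:trial}
\|\xi\|_k\le\theta^{-km}|\cJ^{k-1}_z\xi|\quad\text{for all }\xi\in E_j.
\end{equation}
Give $E_j$ the norm $\|\cdot\|_k$ and the Lebesgue measure for which its unit ball has volume one. By \eqref{eq:LY}, the map $E_j\to E_{j+m}$ has norm at most $C_ke^{\Lambda_*m}$. If $x_{[0,j]}$ is not a trial, it sends some unit vector to a vector of norm at most $C_ke^{\Lambda_*m}\theta^{km}$. For large $m$ its Jacobian is thus at most $e^{N(\Lambda_*+1)m}$, with an extra factor $\theta^{km}$ in the second case.

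By \eqref{eq:jets} with $l=K'$, the Jacobian of $E\to E_j$ is at least $ce^{-N\Lambda_{K'}j}$. Hence the number $Y$ of multiples of $m$ in $[0,n]$ that do not give trials satisfies
\[
Ykm|\log\theta|\le N(\Lambda_*+1+\Lambda_{K'})(n+m)+C.
\]
We choose $k$ so that $Ym\le\epsilon n$ for every $x$ and all large $n$.

\smallskip
\emph{Step 2: regular words.} We claim that there are $N_1$ and $C$ such that each trial $w=x_{[0,j]}$ has a continuation $v$, $|v|\le N_1$, with the following property. For all $z\in U'=z_{p^j}([x_jv])$ and all $\xi\in E_j$ of degree $d+1$,
\begin{equation}\label{eq:regular}
\|\Omega_j\|_k\le C|\Omega_j(z)|,\qquad \|\xi\|_k\le C|\cJ^N_z\xi|,\qquad \|\xi\|_k\le C\sup_{U'}|\iota_e\xi|.
\end{equation}
It suffices to show that every sequence of trials has a subsequence for which one $v$ and one $C$ work.

Choose bases $(\xi_i)$ of the spaces $E_j$, adapted to the two degrees, such that $\|\sum t_i\xi_i\|_k\asymp|t|$ uniformly. Along a subsequence the pasts converge to some $p^\infty$, the points in \eqref{eq:trial} converge to some $z_\infty\in U_{p^\infty}$, and the bases converge in $C^{k-1}$. By \eqref{eq:trial}, the limits span an $N$-dimensional space $E_\infty$ on which $\cJ^{k-1}_z$ is injective for $z$ near $z_\infty$. Since $U_{p^\infty}$ is the closure of its interior, it contains an open ball $O$ such that no nonzero element of $E_\infty$ vanishes on an open subset of $O$.

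Shrink $O$ so that the limit element of degree $d$ has no zero in $O$, and so that the kernels $\cK_l(z)$ of $\cJ^l_z|_{E_\infty}$ have constant dimension on $O$ for $0\le l\le N$. Put $\cK_{-1}=E_\infty$. For some $0\le l\le N$ we have $\cK_{l-1}=\cK_l$. If $z\mapsto\xi_z$ is a $C^1$ section of $\cK_l$, differentiating $\cJ^{l-1}_z\xi_z=0$ shows that its derivatives lie in $\cK_{l-1}=\cK_l$. So $\cK_l(z)$ does not depend on $z$. Its elements vanish on $O$, hence are zero. Thus $\cJ^N_z$ is injective on $E_\infty$ for $z\in O$.

Choose $v$ so that the compact set $z_{p^\infty}([p^\infty_0v])$ lies in $O$. This set has nonempty interior. By (R2), $\iota_e\xi$ does not vanish identically on it for any nonzero $\xi\in E_\infty$ of degree $d+1$. These three nondegeneracy properties pass, with uniform constants, to the late terms of the subsequence. This proves the claim.

Call $wv$ a \emph{regular} word. Let $h=\eta\cdot e_p\in\cV$, and let $\xi\in E_j$ be the image of $\eta\wedge\Omega$. By \eqref{eq:wedge}, $\iota_e\xi=(h\circ\gamma)\Omega_j$, where $\gamma=\gamma_{p,x_1\cdots x_j}$. So \eqref{eq:regular} gives
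\begin{equation}\label{eq:size}
\sup_{[wv]}|h|\asymp\frac{\|\xi\|_k}{\|\Omega_j\|_k}\asymp\frac{|\cJ^N_z\xi|}{|\Omega_j(z)|}\quad\text{for every }z\in U'.
\end{equation}
The H\"older constant of $h\circ\gamma=\langle\iota_e\xi,\Omega_j\rangle/|\Omega_j|^2$ on $U'$ is at most a constant times the same quantity. Subtracting from $h$ one of its values, we obtain the first inequality of (2) at regular words. Here $\vartheta$ depends only on the H\"older exponent of the template.

Now take two trials along $x$ that are both followed by their continuations. Apply \eqref{eq:size} to $h-h(x)$, at the points corresponding to $x$, and compare the two expressions by \eqref{eq:jets}. This gives the second inequality of (2) between the two regular words, with $\Lambda=\Lambda_N+\Lambda_*$. Neither $\Lambda$ nor $\vartheta$ depends on $k$.

\smallskip
\emph{Step 3: recurrence.} Cut $[0,n]$ into blocks of length $m'>N_1$, a multiple of $m$. Fix a family of blocks. By Lemma \ref{lem:trials}, the probability that it contains at least $\epsilon n/m$ trials and no success is at most $e^{-c\epsilon n/m}$, with $c$ independent of $m'$. There are at most $2^{n/m'+1}$ families. For large $m'$ it is therefore likely that the blocks without a success contain fewer than $\epsilon n/m$ trials. By Step 1 their total length is then at most $2\epsilon n$.

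Discard these blocks, the two extreme blocks, and two neighbours on each side of each of them. The remaining set $J$ omits at most $11\epsilon n$ integers. Every $j\in J$ lies between the ends of two regular prefixes of $x$, both within $4m'$ of $j$. By Step 2 and monotonicity, the oscillations of $h$ on the three cylinders are comparable. So both inequalities extend to $J$. Finally rename $\epsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:smooth}}

Fix $L$. It is likely that every subword of $x_{[0,Ln]}$ of length $n$ contains $w_*$. Proposition \ref{prop:lower} then gives (B1) for all $i,j$.

Put $Q=L_0L+2$. Choose $\kappa\in(0,1/2)$ with $e^{2\chi\kappa}\le\theta^{-1/2}$, and let $n_1=\lfloor\kappa n\rfloor$. Take $K$ from Lemma \ref{lem:approx} for the exponent $Q/\kappa$. Then take $K'$ with $e^{\Lambda_*}\theta^{(K'+1)/2}\le e^{-Q}$. Let $p$ and $\cV$ be given by Proposition \ref{prop:V} for the symbol $x_0$.

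First let $0\le i\le n_1$. For pasts $p',p''$ ending in $x_i$, consider $H=(h_{p'}-h_{p''})\circ\sigma^i$ on $[x_{[0,n]}]$. Extend $p,p',p''$ along $x$ up to the letter $x_{2n_1}$. The three extensions share their last $n_1$ symbols. Apply Lemma \ref{lem:approx} twice, and use \eqref{eq:cocycle} and Lemma \ref{lem:A}. We find $\eta$, bounded in every $C^k$, such that
\[
H=\text{const}+(\tilde\eta\cdot e_p)\circ z_p+O(e^{-Qn}),\qquad \tilde\eta=(\eta A_{p,v}^{-1})\circ\gamma_{p,v}^{-1},\quad v=x_1\cdots x_{2n_1}.
\]
The set $z_p([x_{[0,n]}])$ lies in a ball of radius $C\theta^n$ about $z_p(x)$. By \eqref{eq:gamma} this ball lies in $\gamma_{p,v}(B)$, and
\[
\theta^{(K'+1)n}\|\tilde\eta\|_{K'+1}\le Ce^{\Lambda_*n}(e^{2\chi\kappa}\theta)^{(K'+1)n}\le Ce^{-Qn}.
\]
So $H$ is within $Ce^{-Qn}$ of an element of $\cV$.

For $j\ge n$ and any $v'$, the number $D(x_{[i,j]}v')$ is the supremum of $\Osc_{[x_{[0,j]}v']}H$ over $p',p''$. Proposition \ref{prop:V}(2), applied on $[0,Ln]$, now gives (B3) and the bound on $D(wv)$ in (B2), up to additive errors $Ce^{-Qn}$. By (B1) these errors are at most $e^{-n}D(x_{[i,j']})$, and can be absorbed.

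To treat all $i$, apply this to $\sigma^{i_0}x$ for each multiple $i_0\le Ln$ of $n_1$. The number of such shifts is bounded independently of $n$ and $\epsilon$. Removing all their exceptional times gives $J$. The same argument for the reversed flow gives $I$ and the bound on $D(vw)$. \qed

\section{Proof of Proposition \ref{prop:3d}}\label{sec:3d}

In dimension three we take the sets $U_\alpha,S_\alpha$ to be intervals \cite{Rat1}. Fix $0<\delta<\min(1,r-2)$ such that the weak holonomies are uniformly $C^{1+\delta}$ \cite{Ha}. The charts of Section \ref{sec:templates} are now uniformly $C^{2+\delta}$. Along $W_p$ we have $\omega=dt-a_p(z)\,dy$, where $a_p$ is uniformly H\"older and continuous in $p$.

Let $s(w)$ be the stable contraction along $w$, and $u(w)$ the inverse of the unstable expansion. Up to bounded factors, they are exponentials of Birkhoff sums of H\"older functions. They are comparable to lengths of intervals with disjoint interiors, so their sums over the words of a given length are bounded. For $w=w_0\cdots w_n$ put $s_m=s(w_{[0,m]})$ and $u_m=u(w_{[m,n]})$.

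\begin{lemma}\label{lem:3d}
Let $p,p'$ end in $w=w_0\cdots w_n$, and write $W_{p'}=\{y=\varphi(z),\,t=\psi(z)\}$ in the chart of $p$.
\begin{enumerate}
\item $\|\varphi\|_{1+\delta}\le Cs_n$, and $\min|\varphi|\ge cs_n$ for a suitable $p'$.
\item $\psi=c_0+c_1\zeta+\tilde\psi$, where $c_0,c_1$ are constants, $\|\log\zeta'\|_\delta\le C$, and
\[
|c_1|\le C\sum_{m\le n}s_mu_m,\qquad\|\tilde\psi\|_{1+\delta}\le C\sum_{m\le n}s_mu_m^{1+\delta}.
\]
\item $h_{p'}-h_p=(a_p\varphi-\psi)\circ z_p+O(\theta^ns_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each forward transition between charts along $p$ has the form
\begin{equation}\label{eq:transition}
(z,y,t)\mapsto\big(P(z,y),\ G(z,y)y,\ t+R(z,y)y\big),
\end{equation}
with $\log|G|$ and $R$ bounded in $C^{1+\delta}$. Let $(\varphi_m,\psi_m)$ be the graph of the preimage leaf of $W_{p'}$ at step $m$. Let $z_m(z)$ be the coordinate at step $m$ of the point of $W_{p'}$ over $z$. Then
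\[
\varphi=\varphi_0(z_0)\prod_{m<n}G_m(z_m),\qquad \psi=\psi_0(z_0)+\sum_{m<n}(R_m\varphi_m)(z_m),
\]
where $G_m,R_m$ are the restrictions of $G,R$ to the graphs.

Put $\zeta=(z_0-z_0(0))/z_0'(0)$. Bounded distortion gives $\|\log\zeta'\|_\delta\le C$ and $z_m'=z_m'(0)\zeta'(1+O_{C^\delta}(u_m^\delta))$, with $|z_m'(0)|\asymp u_m$. The product formula now gives (1); for the lower bound choose the two leaves a definite distance apart at step $0$. Also, for any $\phi$ with $\|\phi\|_{1+\delta}\le1$,
\[
\phi\circ z_m=\text{const}+\phi'(z_m(0))z_m'(0)\,\zeta+O_{C^{1+\delta}}(u_m^{1+\delta}).
\]
Since $\|R_m\varphi_m\|_{1+\delta}\le Cs_m$, summation gives (2). In particular $\|\psi'\|_0\le C\theta^n$. In \eqref{eq:exact} we have $y=\varphi(z)+O(s_n^2)$, $Z(y)=z+O(s_n)$ and $T(y)=a_p(z)y+O(s_n^2)$. This gives (3).
\end{proof}

\subsection{The case of a smooth template}

Suppose that $\omega$ is $C^{1+\delta}$ along some unstable arc. Pushing the arc forward, we find for each symbol a past ending in it whose function $a$ is $C^{1+\delta}$ on $B$. Given a long word $w$, let $p$ be the extension along $w$ of the past chosen for $w_0$.

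By \eqref{eq:transition}, the successive functions $a_m$ satisfy $a_{m+1}(z_{m+1})G(z_m,0)=a_m(z_m)+R(z_m,0)$, where the $z_m$ now refer to $W_p$. With $Y_m=\prod_{l<m}G(z_l,0)$, this gives
\[
a_pY_n=a_0(z_0)+\sum_{m<n}R(z_m,0)Y_m .
\]
As in the lemma, the derivative of the right side has $C^\delta$ norm at most $C\sum s_mu_m$. Since $a_p$ is bounded, $\|a_p\|_{1+\delta}\le Cs_n^{-1}\sum s_mu_m$.

View temporal functions as functions on $U_\alpha$, $\alpha=w_n$. By Lemma \ref{lem:3d}, for any $p',p''$ ending in $w$, the function $h_{p'}-h_{p''}$ is within $C\theta^ns(w)$ of a function whose derivative has $C^\delta$ norm at most $C\sum s_mu_m$.

The words $w$ of length $n+1$ ending in $\alpha$ subdivide the interval $S_\alpha$. Any temporal function on $U_\alpha$ is therefore a telescoping sum of such differences, with at most one term for each $w$. We have $\sum_ws(w)\le C$, and $\sum_ws_mu_m\le C$ for each $m$. So for every past $p$ and all large $n$,
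\[
h_p=\phi_n+O(\theta^n),\qquad\|\phi_n\|_{1+\delta}\le Cn .
\]
By interpolation $\sum\|\phi_{n+1}-\phi_n\|_1$ converges. Thus the $h_p$ are uniformly $C^1$, and $D(w)\le Cu(w)$.

The sides of the rectangles cut any small quadrilateral into finitely many quadrilaterals, each lying in one rectangle up to the flow. So non-integrability implies that some $h_p$ is nonconstant. Then $|h_p'|\ge c$ on some cylinder $[w_*]$. Joining $w_*$ to $w$ by a word $v$ of bounded length gives $D(w)\ge D(w_*vw)\ge cu(w)$. Hence $D\asymp u$, and (B1)--(B3) hold for all indices.

\subsection{The case of rough templates}

By time reversal, it remains to treat the case where $\omega$ is $C^{1+\delta}$ along no unstable arc and no stable arc, and $\int\operatorname{div}X\,d\nu_F\ge0$. Call $w$ \emph{tempered}, with constant $C_1$, if
\begin{equation}\label{eq:tempered}
\sum_{m\le n}s_mu_m^{1+\delta}\le C_1s_n .
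\end{equation}

For large $C_1$ it is likely that, for all but $\epsilon n$ values of $j\le Ln$, all the words $x_{[i,j]}$ are tempered. To see this, note that $u^{1+\delta}/s$ is comparable to the exponential of a Birkhoff sum with negative mean, say $-2\beta$. Call an interval bad if its length $l$ is at least $m_1$ and its sum exceeds $-\beta l$. If $j$ is not the right end of a bad interval, \eqref{eq:tempered} holds with $C_1=C_1(m_1)$.

If there are $\epsilon n$ such right ends, a greedy choice from the right gives disjoint bad intervals of total length at least $\epsilon n$. By large deviations and the Gibbs property, a given family of this kind is bad with probability at most $C^{Ln/m_1}e^{-c\epsilon n}$. The number of families is at most $e^{CLn(\log m_1)/m_1}$. So a large $m_1$ suffices. Let $J$ be the set of the remaining $j$.

Next, $D(w)\ge cs(w)$ for long tempered words. Otherwise, take a sequence of them with $D(w)/s_n\to0$ and $n\to\infty$, and choose $p'$ as in Lemma \ref{lem:3d}(1). Parts (2) and (3) force $|c_1|\le Cs_n$. Then $\varphi/s_n$ and $(\psi-c_0)/s_n$ have subsequential $C^{1+\delta}$ limits $\varphi_\infty,\psi_\infty$, and $\varphi_\infty$ has no zero. For a limit past $p$, the function $a_p\varphi_\infty-\psi_\infty$ is constant on $U_p$. So $a_p$ is $C^{1+\delta}$ there, a contradiction. This proves (B1).

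For a long tempered $w$ and any $p,p'$ ending in $w$, Lemma \ref{lem:3d} gives $h_{p'}-h_p=\text{const}-c_1\zeta+O(s_n)$. Hence $D(w)\asymp s(w)+\sup_{p,p'}|c_1|$. Up to an error $O(\theta^nD(w))$, the function $h_{p'}-h_p$ therefore has H\"older constant $O(D(w))$. By \eqref{eq:cocycle} this is the bound on $D(wv)$ in (B2). If $wv$ is also tempered, then for some $\chi$ depending only on the flow and the partition,
\[
D(wv)\ge ce^{-\chi|v|}\sup|c_1|-Cs(w),\qquad D(wv)\ge cs(wv)\ge ce^{-\chi|v|}s(w).
\]
Together these give (B3) with $\Lambda=2\chi$.

It remains to bound $D(vw)$. If $\int\operatorname{div}X\,d\nu_F=0$, apply the preceding argument to the reversed flow. If the integral is positive, we can choose $J$ so that \eqref{eq:tempered} holds with $\delta=0$. In particular $u(w)\le Cs(w)$. Apply Lemma \ref{lem:3d} to $vw$, and split the sum $\sum s_mu_m$ between the positions in $w$ and those in $v$. This yields
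\[
D(vw)\le Cs(v)s(w)+C|v|\theta^{|v|}u(w)\le C|v|\theta^{|v|}D(w).
\]
So (B2) holds for every $i$. \qed

\section{Proof of Proposition \ref{prop:dolg}}\label{sec:dolg}

By complex conjugation we may assume $b>0$. Put $n=\lfloor\log b/(4L_0)\rfloor$.

\subsection{Choosing the scales}

Call a word $w$ \emph{good} if
\begin{equation}\label{eq:good}
C_0^{-1}\le bD(w)\le1,\qquad bD(vw),\ bD(wv)\le C_0\theta^{|v|}\quad\text{for all }v.
\end{equation}

\begin{lemma}\label{lem:good}
For suitable $C_0$ and $\theta$, independent of $b$, it is likely that good subwords of $x$ begin at $n/2$ or more positions $i\in[0,n]$.
\end{lemma}

\begin{proof}
Choose $L$ so that $b\le\theta^{-Ln/2}$, and so that $bD(w)\le1$ whenever $|w|\ge(L-2)n$. Take $\Lambda,\vartheta$ from Definition \ref{def:bal}. Put $\Lambda'=1+\Lambda/|\log\vartheta|$ and $\epsilon=1/(2+4\Lambda')$.

Let $i\in I\cap[0,n]$. The set $J$ meets $[2n,3n]$ and $[(L-1)n,Ln]$. By (B1) there are consecutive elements $2n\le j^-<j^+$ of $J$ with
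\[
bD(x_{[i,j^-]})>1\ge bD(x_{[i,j^+]}).
\]
Suppose $i<i'$ give the same gap, of length $t=j^+-j^-$. By (B3), and by (B2) for $x_{[i',j^+]}$,
\[
1<Ce^{\Lambda t}\,bD(x_{[i,j^+]})\le2C^2e^{\Lambda t}\vartheta^{i'-i}.
\]
So there is $t_0\ge2$ such that a gap of length $t\ge t_0$ arises from at most $\Lambda't$ values of $i$. Such gaps have total length at most $2\epsilon n$. This leaves at least $n-\epsilon n-2\Lambda'\epsilon n=n/2$ values of $i$ with $t<t_0$.

For these, $w=x_{[i,j^+]}$ satisfies $bD(w)\ge C^{-1}e^{-\Lambda t_0}$. By (B2) and Lemma \ref{lem:D}, both $bD(vw)$ and $bD(wv)$ are at most $C\min(\vartheta^{|v|}+\vartheta^n,\,b\theta^{|v|})$. Replacing $\theta$ by $\max(\theta^{1/2},\vartheta^{1/L})$ gives \eqref{eq:good}.
\end{proof}

\subsection{An inductive scheme}

Let $\|u\|_{\theta,b}\le1$ and $|a|\le1$. Put $\Gamma=f+(a+ib)\tau-|a|\max\tau$, so that $\operatorname{Re}\Gamma\le f$. Let $u_m=e^{-m|a|\max\tau}\cL^m_{a,b}u$ be the iterates with weight $e^\Gamma$.

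We will choose a large $N$, and then a small $\kappa\le1-\theta$, both independent of $a,b$. Let $m_1$ be the least integer with $b\theta^{(m_1-N)/2}\le1$. We construct majorants
\begin{equation}\label{eq:major}
|u_m|^2\le H_m,\qquad H_0=1,\qquad H_m=(1-\kappa1_{G_m})\,\cM H_{m-1}.
\end{equation}
Here $G_m$ is empty for $m<m_1$. For $m\ge m_1$ it is a union of cylinders $[wv_m(w)]$ with $|v_m(w)|=N$, one for each good word $w$. Note that $H_m\ge(1-\kappa)^k\cM^kH_{m-k}$. Outside $G_m$, the inductive step is the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:smooth}
Suppose \eqref{eq:major} holds up to $m\ge m_1-N$. If $w$ is good, $|v|=N$ and $y,y'\in[vw]$, then $|u_m(y)-u_m(y')|\le C\theta^NH_m(y)^{1/2}$, with $C$ independent of $N$ and $\kappa$.
\end{lemma}

\begin{proof}
Put $Q_k=\sum_{|v'|=k}e^{\Gamma_k(v'y')}u_{m-k}(v'y)$, so that $Q_0=u_m(y)$. For a symbol $\alpha$, Lemma \ref{lem:D} and \eqref{eq:good} give
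\[
|e^{\Gamma(\alpha v'y)}-e^{\Gamma(\alpha v'y')}|\le Ce^{f(\alpha v'y)}\big(\theta^{k+N}+bD(v'vw)\big)\le C\theta^{k+N}e^{f(\alpha v'y)}.
\]
By bounded distortion and $1-\kappa\ge\theta$, it follows that
\[
|Q_k-Q_{k+1}|\le C\theta^{k+N}\cM^{k+1}|u_{m-k-1}|(y)\le C\theta^{k/2+N}H_m(y)^{1/2}.
\]
Finally $|Q_m-u_m(y')|\le b\theta^{m+N}\le\theta^NH_m(y)^{1/2}$, since $H_m\ge\theta^m$. Summing over $k$ proves the lemma.
\end{proof}

\subsection{Cancellation on good words}

Let $m\ge m_1$ and let $w$ be good. Choose $p,p'$ and $y_1,y_2\in[w]$ such that the values of $b(h_p-h_{p'})$ at $y_1$ and $y_2$ differ by a number in $[1/(2C_0),1]$. Let $v,v'$ be the words of length $N$ that precede the last letter of $p,p'$. Let $Y_1,Y_2$ be the cylinders of length $|w|+N$ containing $y_1,y_2$.

Consider $\Psi=b(\tau_N(v\,\cdot)-\tau_N(v'\,\cdot))$. By Lemma \ref{lem:D} and \eqref{eq:good}, it differs from $b(h_p-h_{p'})$ by a function of oscillation $O(\theta^N)$ on $[w]$. It also has oscillation $O(\theta^N)$ on each $Y_i$. For large $N$, its values on $Y_1$ and on $Y_2$ therefore differ by at least $1/(3C_0)$ and at most $2$. Now write
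\[
u_m(y)=\sum_{|v''|=N}e^{\Gamma_N(v''y)}u_{m-N}(v''y).
\]

We claim that on one of $Y_1,Y_2$,
\begin{equation}\label{eq:gain}
|u_m(y)|\le\sum_{|v''|=N}\varepsilon_{v''}e^{f_N(v''y)}H_{m-N}(v''y)^{1/2},
\end{equation}
where all $\varepsilon_{v''}\le1$ and one of them, possibly depending on $y$, is at most $1-c$. This is clear if $|u_{m-N}|\le\frac34H_{m-N}^{1/2}$ on all of $[vw]$, or on all of $[v'w]$.

Otherwise, Lemma \ref{lem:smooth} shows that the argument of $u_{m-N}$ varies by $O(\theta^N)$ on each of these two cylinders. The angle between the terms $v$ and $v'$ is then $\Psi+\text{const}+O(\theta^N)$. For large $N$, it stays at distance at least $1/(8C_0)$ from $2\pi\mathbb Z$ on one of $Y_1,Y_2$. Complex numbers at such an angle satisfy $|z+z'|\le|z|+|z'|-c\min(|z|,|z'|)$. The right side increases with $|z|$ and $|z'|$, so \eqref{eq:gain} follows.

Let $[wv_m(w)]$ be this cylinder. On it, \eqref{eq:gain} and the Cauchy--Schwarz inequality give $|u_m|^2\le(1-c_N)\cM^NH_{m-N}$ for some $c_N>0$. Choose $\kappa$ with $(1-\kappa)^N\ge1-c_N$. Then $|u_m|^2\le H_m$ on $G_m$, which completes the induction.

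\subsection{Concluding the proof}

By duality,
\[
\int H_{m_1+n}\,d\nu=\int\prod_{i=0}^n(1-\kappa1_{G_{m_1+i}})\circ\sigma^i\,d\nu .
\]
Call $x_{[0,j]}$ a trial if $x_{[i,j]}$ is good for some $i\le n$. For the least such $i$, give it the continuation $v_{m_1+i}(x_{[i,j]})$. By \eqref{eq:good}, at most a bounded number $N_0$ of good subwords share a left end or a right end. So the product is at most $(1-\kappa)^{S/N_0}$, and Lemma \ref{lem:good} makes $T\ge n/(2N_0)$ likely. Lemma \ref{lem:trials} now gives $\int|u_{m_1+n}|^2d\nu\le b^{-c}$.

The Lasota--Yorke inequality reads $|u_{m+k}|_\theta\le C(b\sup|u_m|+\theta^k|u_m|_\theta)$; in particular $|u_m|_\theta\le Cb$. For $k=\lceil C\log b\rceil$ with $C$ large, the spectral gap of $\cM$ gives
\[
|u_{m_1+n+k}|\le\cM^k|u_{m_1+n}|\le b^{-c}.
\]
Applying the Lasota--Yorke inequality again, $\|u_m\|_{\theta,b}\le b^{-c}$ for $m\ge m_1+n+2k$. For $m=O(\log b)$ and small $|a|$, the factor $e^{m|a|\max\tau}$ is at most $b^{c/2}$. \qed

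\section{Proof of Theorem \ref{thm:C2}}\label{sec:C2}

Let $A$ be the automorphism, with eigenvalues $\lambda^{\pm1}$, $\lambda>1$, and orthonormal eigencoordinates $(u,s)$. Let $S_n$ denote Birkhoff sums. The flow of $X_0/\varrho$ has return time $R(x)=\int_0^1\varrho(x,t)\,dt$ to $\T^2$. Every smooth $C^2$-small change of $R$ comes from such a change of $\varrho$.

\begin{lemma}\label{lem:flatten}
Let $R\in C^\infty(\T^2)$ with $\partial_u\partial_sR(0)\ne0$, and let $\epsilon>0$. There is a compact invariant set $\cK$ of entropy greater than $\log\lambda-\epsilon$ with the following property. There are smooth $R',\phi$, with $\|R'-R\|_2$ and $\|\phi\|_0$ arbitrarily small, such that $R'-\phi\circ A+\phi$ takes finitely many values on a neighbourhood of $\cK$.
\end{lemma}

\begin{proof}
The function $G=\partial_u\partial_sR$ has mean zero and is not a coboundary. Use a Markov coding of $A$. By the central limit theorem, for large $n$ there are at least $c\lambda^n$ words of length $n$ on whose cylinders $S_nG>\sqrt n$, and at least $c\lambda^n$ with $S_nG<-\sqrt n$. Concatenate such words, with connecting words of a fixed length, always choosing the sign opposite to that of the sum so far. The sums stay bounded. Taking $n$ and then $C_2$ large, we see that
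\[
\cK=\{x:|S_kG(A^ix)|\le C_2\text{ for all }i\in\mathbb Z,\ k\ge0\}
\]
has entropy greater than $\log\lambda-\epsilon$. It does not contain $0$.

Let $N_\ell$ be the open $\ell$-neighbourhood of $\cK$. For small $\ell$ its components have diameter at most $C\ell$. Otherwise there are arbitrarily small $\ell$ and $2\ell$-chains in $\cK$ that cross a square of side $C'\ell$, with $C'$ as large as we wish. Given $\epsilon'>0$, apply a positive or negative power of $A$ that expands the crossing direction by about $\epsilon'/\ell$. The image is an $O(\epsilon')$-chain in $\cK$ along a segment of an irrational line, of length about $C'\epsilon'$. Letting $C'\to\infty$ and then $\epsilon'\to0$ shows that $\cK$ is dense, which is false.

Define a $1$-form $\xi$ by
\[
\xi_u=\sum_{k\ge1}\lambda^{-k}(\partial_uR)\circ A^{-k},\qquad \xi_s=-\sum_{k\ge0}\lambda^{-k}(\partial_sR)\circ A^k .
\]
Then $A^*\xi-\xi=dR$. Let $y=x+(u,s)$ with $|y-x|\asymp\lambda^{-m}$. Expanding the terms with $k<m$ to first order and bounding the others gives
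\[
\xi_s(y)-\xi_s(x)=-u\,S_mG(x)+O(\lambda^{-m}),
\]
and similarly for $\xi_u$. Hence
\begin{equation}\label{eq:lip}
|\xi(y)-\xi(x)|\le C|y-x|\quad\text{for }x\in\cK,\ y\in\T^2.
\end{equation}

Given $\eta>0$, there is a continuous field $\beta$ of symmetric bilinear forms with $|D^2R-(A^*\beta-\beta)|\le\eta$ on $\cK$. Indeed, the $uu$ and $ss$ equations are solved exactly by geometric series. For the mixed entry, $-\frac1m\sum_{k<m}S_kG$ leaves the error $S_mG/m$.

In each component of $N_\ell$ choose a point $x\in\cK$, and on that component set
\[
\phi_\ell(y)=\xi(x)(y-x)+\tfrac12\beta(x)(y-x,y-x).
\]
On each component of $N_{\ell/\lambda}$, the function $R-\phi_\ell\circ A+\phi_\ell$ is given by a single formula, which makes sense on a ball of radius $C\ell$. On this ball its gradient is $O(\ell)$ by \eqref{eq:lip}, and its Hessian is at most $2\eta$ for small $\ell$. Subtract a constant on each component to make the function $O(\ell^2)$. Then multiply by a standard cutoff equal to $1$ on $N_{\ell/(3\lambda)}$ and supported in $N_{\ell/(2\lambda)}$. The resulting smooth function $\psi_\ell$ satisfies
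\[
\|\psi_\ell\|_1\le C\ell,\qquad |D^2\psi_\ell|\le2\eta+C\,1_{N_\ell\setminus N_{\ell/(3\lambda)}},
\]
with $C$ independent of $\ell$. Moreover $R-\psi_\ell-\phi_\ell\circ A+\phi_\ell$ takes finitely many values near $\cK$.

Let $\psi$ and $\phi$ be the averages of $\psi_\ell$ and $\phi_\ell$ over $\ell=\ell_0(3\lambda)^{-j}$, $1\le j\le k$, with $\phi$ cut off away from $\cK$. The sets $N_\ell\setminus N_{\ell/(3\lambda)}$ are disjoint, so $|D^2\psi|\le2\eta+C/k$. Take $R'=R-\psi$, with $\eta$ small, then $k$ large and $\ell_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C2}]
Let $Z_j$ be the set of positive $\varrho\in C^2(M)$ for which the invariant volume satisfies \eqref{eq:mix} with $C=j$ and $\kappa=1/j$. It is closed. We show that it has empty interior.

Start from a smooth $\varrho$ with $\partial_u\partial_sR(0)\neq0$; such functions are dense. Choose $\epsilon<\min R/(16j)$. Perturb $\varrho$ by Lemma \ref{lem:flatten}, and let $g$ be the new flow. The points $g^{-\phi(x)}(x,0)$ form a smooth cross-section with return time $\tilde R=R'-\phi\circ A+\phi\ge\frac12\min R$. On a neighbourhood of $\cK$, the function $\tilde R$ takes finitely many values, say $q$.

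Bowen balls of length $n$ have area at least $c\lambda^{-n}$. By the entropy bound, the points whose first $n$ iterates stay in this neighbourhood have area at least $ce^{-\epsilon n}$. On them $S_n\tilde R$ takes at most $(n+1)^q$ values. So one value $T_n\ge\frac n2\min R$ is taken on a set of area at least $cn^{-q}e^{-\epsilon n}$.

Let $\ell=e^{-2\epsilon n}$. Take $0\le\Phi\le1$ equal to $1$ within flow time $\ell$ of the section, supported within time $2\ell$, and with $\|\Phi\|_1\le C/\ell$. For large $n$,
\[
\int\Phi\circ g^{T_n}\,\Phi-\Big(\int\Phi\Big)^2\ge c\ell n^{-q}e^{-\epsilon n}-C\ell^2\ge e^{-4\epsilon n}.
\]
Membership in $Z_j$ would bound the left side by $Ce^{4\epsilon n-T_n/j}$, which is smaller for large $n$. So the perturbed function is not in $Z_j$.

Thus $\bigcup_jZ_j$ is meagre. For a residual set of $\varrho$, two given closed orbits have an irrational ratio of periods. The flow is then not a constant time suspension, and so it is topologically mixing \cite{P}.
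\end{proof}

\end{document}
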